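\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\wt}{\widetilde}
\newcommand{\Br}[1]{\langle #1\rangle}
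\newcommand{\BL}[1]{\langle #1\rangle_{\Lambda}}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\Bad}{\operatorname{Bad}}
\newcommand{\Dev}{\operatorname{Dev}}
\newcommand{\Cl}{\operatorname{Cl}}

\title{Relaxation of extensive perturbations of steady states\\ for the Hartree equation for random fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-12mm}

\begin{abstract}
We consider the Hartree equation for infinitely many fermions in $\R^d$, $d\ge3$, written for random fields. Its linearly stable steady states are known to be asymptotically stable under perturbations that decay at spatial infinity. Here the perturbation fills the whole space: it is disordered and statistically homogeneous, with short-range correlations and a fixed small amplitude $\ep$. We prove that, once the disorder is resampled on a set of density at most $\exp(-\ep^{-c})$, the solution is almost surely global and converges to a new, deterministic steady state. The convergence is uniform in space, at the rate $t^{-d/2+\theta}$ for any $\theta>0$. Without resampling, uniform convergence is false in general.

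The result covers Fermi, Bose and Boltzmann gases at positive temperature with a repulsive contact or Yukawa interaction of any strength. For weak interactions the initial state need not be close to a steady state. It may be, for example, an infinite Slater determinant of localized orbitals.
\end{abstract}

\noindent{\bf 2020 MSC} Primary, 35Q40. Secondary, 35B35, 35B40, 35R60, 82C10.

\noindent{\bf Keywords---}Hartree equation, Landau damping, Infinite volume, Random fields, Multiscale analysis, Lov\'asz local lemma.

\tableofcontents

\section{Introduction}
This paper is concerned with the long-time behaviour of solutions to
\begin{align}\label{NLH}\tag{NLH}
 i\partial_tX=-\Delta X+(w*\BE[|X|^2])X,\qquad t\ge0,\quad x\in\R^d .
\end{align}
The unknown is a complex random field, and the interaction $w$ is a finite signed measure. This model for infinitely many fermions is due to de Suzzoni \cite{dS}. The covariance $\gamma(t,x,x')=\BE[X(t,x)\overline{X(t,x')}]$ is the kernel of the one-body density matrix, and it solves
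\begin{align}\label{gamma}
 i\partial_t\gamma=[-\Delta+w*\rho_\gamma,\gamma],\qquad \rho_\gamma(x)=\gamma(x,x).
\end{align}
Let $dW$ be a circular complex white noise on $\R^d_\xi$, and put $\hat w(k)=\int e^{-ik\cdot x}dw(x)$. Each $f\in L^2$ gives a solution
\begin{align*}
 Y_f(t,x)=\int e^{ix\cdot\xi-it(|\xi|^2+\hat w(0)\|f\|_{L^2}^2)}f(\xi)\,dW(\xi),
\end{align*}
whose covariance is $H_f(x-x')$ at all times, where $H_f(y)=\int e^{iy\cdot\xi}|f(\xi)|^2d\xi$. It describes a homogeneous gas with momentum distribution $|f|^2$. The choices $|f|^2=(e^{(|\xi|^2-\mu)/T}+1)^{-1}$, $(e^{(|\xi|^2-\mu)/T}-1)^{-1}$ with $\mu<0$, and $e^{-(|\xi|^2-\mu)/T}$ are the Fermi, Bose and Boltzmann gases at temperature $T>0$.

Let us review what is known about these steady states. Lewin and Sabin \cite{LS1,LS2} set up the stability problem for \eqref{gamma} and proved scattering for $d=2$. Chen, Hong and Pavlovi\'c \cite{CHP} treated $d\ge3$, and Collot and de Suzzoni \cite{CS1,CS2} treated \eqref{NLH}. Hadama \cite{H1,H2} removed the smoothness assumption on $f$ and thereby reached the Fermi gas at zero temperature. Borie, Hadama and Sabin \cite{BHS} obtained scattering at the critical regularity for all $d\ge3$. Pointwise decay of the density is due to You \cite{Y} and, uniformly in the Planck constant, to Smith \cite{Sm}. Nguyen and You \cite{NY} included an exchange term.

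In all these works the perturbation is compact, or decays at spatial infinity. It is then negligible compared with the gas, and the limit is the state one started from. The basic question about approach to equilibrium is a different one: \emph{does an infinite gas which is out of equilibrium everywhere become homogeneous?} For free particles this goes back to Lanford and Robinson \cite{LR}; see also \cite{GKFGE}. For the Vlasov equation, the classical counterpart of \eqref{gamma}, nonlinear Landau damping is known for periodic perturbations \cite{MV}, with a smallness condition depending on the period, and for localized ones \cite{BMM}. He and Luo \cite{HL} study the transition between these two settings. We are not aware of a result, for either equation, that covers all times for a spatially mixing perturbation of fixed amplitude in infinite volume. We prove such a result for \eqref{NLH}.

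\subsection{Main results}
We assume throughout that $\int\Br{x}^jd|w|(x)<\infty$ for every $j$. This allows the delta measure. For a Schwartz function $H$ we put
\begin{align*}
 K(\tau,k)=2\hat w(k)\sin(\tau|k|^2)H(-2\tau k).
\end{align*}
Linear stability of $(w,H)$ is expressed by the Penrose condition
\begin{align}\label{P}\tag{P}
 \inf_{k\in\R^d,\ \operatorname{Re}\lambda\ge0}\Big|1+\int_0^\infty e^{-\lambda\tau}K(\tau,k)\,d\tau\Big|>0 .
\end{align}
It holds whenever $\|\hat w\|_{L^\infty}$ is small, because $\int_0^\infty|K|\,d\tau\le C(H)\|\hat w\|_{L^\infty}$. For $d\ge3$ it also holds for the three thermal gases above if $w$ is a positive measure and $\hat w$ is radial, nonnegative and nonincreasing \cite[Theorem 3.2]{Y}.

Next we describe the perturbations. A \emph{configuration} is a locally finite subset of $\R^d$ whose points carry marks in a fixed standard probability space. The \emph{disorder} $\si$ is a Poisson configuration of constant intensity with independent marks. It is frozen: the expectation $\BE$ in \eqref{NLH} does not act on it. We write $\bP$ and $\bE$ for probability and expectation over the disorder, and $B_r(x)$ for open balls, with $B_r=B_r(0)$.

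A measurable function $z(\si;x,\xi)$, defined for all configurations, is a \emph{local profile} if $z(\si;x,\xi)=z(\si-x;0,\xi)$, if $z(\si;0,\cdot)$ depends only on $\si|_{B_1}$, and if
\begin{align*}
 \sup_{\si,x,\xi}\Br{\xi}^{j}|\nabla^{j'}_{x,\xi}z(\si;x,\xi)|<\infty\qquad\text{for all }j,j'.
\end{align*}
The initial data are
\begin{align}\label{data}
 X_0(\si;x)=\int e^{ix\cdot\xi}\big(f(\xi)+\ep z(\si;x,\xi)\big)\,dW(\xi).
\end{align}
For an example, let $x_j$ run over those points of $\si$ with no other point within distance $1/2$, and let $\phi\in C_c^\infty(B_{1/4})$. Then $z=f(\xi)\sum_j\phi(x-x_j)$ gives $X_0=(1+\ep\sum_j\phi(x-x_j))Y_f(0)$.

\begin{theorem}\label{main}
Let $d\ge3$ and $0<\theta<1/2$. Let $f$ be a Schwartz function such that $(w,H_f)$ satisfies \eqref{P}, and let $z$ be a local profile. Then there are $\ep_0,c,C>0$ with the following property. For $0<\ep\le\ep_0$ there exist a random configuration $\si^\sharp$, coupled to $\si$, and a deterministic $f_\infty\in L^2$ such that:
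\begin{itemize}
\item[(i)] The pair $(\si,\si^\sharp)$ is stationary and mixing under translations. With probability at least $1-\exp(-\ep^{-c})$, the two configurations coincide in the ball of radius $\exp(\ep^{-c})$ about the origin.
\item[(ii)] Almost surely, \eqref{NLH} has a global centered Gaussian solution with $X(0)=X_0(\si^\sharp)$, and its covariance satisfies
\begin{align}\label{decay}
 \sup_{x,x'\in\R^d}|\gamma(t,x,x')-H_{f_\infty}(x-x')|\le C\ep^{1-\theta}\Br{t}^{-d/2+\theta}\qquad(t\ge0).
\end{align}
In particular, the finite-dimensional distributions of $X(t)$ converge to those of $Y_{f_\infty}(0)$.
\item[(iii)] Almost surely, $e^{-it\Delta}\gamma(t)e^{it\Delta}$ converges in operator norm as $t\to\infty$.
\item[(iv)] For all $y$, we have $|H_{f_\infty}(y)-\bE\,\BE[X_0(\si;y)\overline{X_0(\si;0)}]|\le C\ep^{2-2\theta}$.
\end{itemize}
\end{theorem}

The covariance in (ii) is unique in the class of \emph{regular} solutions defined in Section \ref{prelim}. By (iv), the limit remembers the averaged initial momentum distribution. In general $|f_\infty|^2$ is therefore different from $|f|^2$, and it is not thermal.

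For weak interactions, no steady state is needed to start with.

\begin{corollary}\label{weak}
Let $d\ge3$ and $0<\theta<1/2$. Let $w$ be arbitrary as above, let $z$ be any local profile, and put $X_0(\si;x)=\int e^{ix\cdot\xi}z(\si;x,\xi)\,dW(\xi)$. If $\ep>0$ is small, then (i)--(iii) hold for \eqref{NLH} with interaction $\ep w$, with $\ep^{1-\theta}$ replaced by $\ep^{-\theta}$ in \eqref{decay}.
\end{corollary}

For instance, take $x_j$ and $\phi$ as above with $\|\phi\|_{L^2}=1$, and let $z=\sum_j\phi(x-x_j)e^{-i(x-x_j)\cdot\xi}\,\mathcal F\phi(\xi)$, where $\mathcal F$ is the unitary Fourier transform. Then $\gamma(0)$ is the projection onto the orthonormal orbitals $\phi(\cdot-x_j)$. Thus Corollary \ref{weak} describes an amorphous solid melting into a homogeneous gas.

The passage from $\si$ to $\si^\sharp$ cannot be omitted, since a Poisson configuration contains arbitrarily large atypical regions.

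\begin{proposition}\label{necessary}
Let $f$ be a Schwartz function and $z$ a local profile which vanishes for the empty configuration. Assume that $\bE\|f+\ep z(\si;0,\cdot)\|_{L^2}^2\neq\|f\|_{L^2}^2$. Then, almost surely, the covariance of $X_0(\si)$ generates no global regular solution of \eqref{gamma} whose density converges uniformly to a constant.
\end{proposition}

\begin{remark}
We do not know whether convergence on compact sets holds for the unmodified disorder. Our proof also uses the smoothness of $f$, so Theorem \ref{main} does not include the Fermi gas at zero temperature.
\end{remark}

\subsection{Strategy}
We work with the covariance in the variables $u(t,x,y)=\gamma(t,x+y/2,x-y/2)$. Equation \eqref{gamma} becomes
\begin{align}\label{IVP}\tag{IVP}
 \partial_tu=2i\nabla_x\cdot\nabla_yu+\CN(w*\rho_u,u),\qquad u(0)=H(y)+\ep q(\si;x,y),
\end{align}
where
\begin{align*}
 \rho_u(x)=u(x,0),\qquad \CN(V,u)=-i\big(V(x+y/2)-V(x-y/2)\big)u(x,y).
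\end{align*}
We call a measurable function $q$ a \emph{local kernel} if $q(\si;x,y)=q(\si-x;0,y)$, if $q(\si;0,y)$ depends only on $\si|_{B_{1+|y|}}$, and if $\sup_{\si,x,y}\Br{y}^j|\nabla_{x,y}^{j'}q|<\infty$ for all $j,j'$. The data \eqref{data} lead to $H=H_f$ and to a local kernel whose bounds are uniform in $\ep\le1$. The bulk of the paper proves the following statement.

\begin{theorem}\label{cov}
Let $d\ge3$ and $0<\theta<1/2$. Let $H$ be a Schwartz function satisfying \eqref{P}, and let $q$ be a local kernel. For small $\ep>0$ there are $\si^\sharp$ as in Theorem \ref{main}(i) and a deterministic, continuous $H_\infty\in L^1\cap L^\infty$ such that, almost surely, \eqref{IVP} with configuration $\si^\sharp$ has a unique global regular solution. Moreover,
\begin{align*}
 \|u(t)-H_\infty\|_{L^\infty_{x,y}}\le C\ep^{1-\theta}\Br{t}^{-d/2+\theta},\qquad
 \|H_\infty-H-\ep\bE q(\si;0,\cdot)\|_{L^\infty}\le C\ep^{2-2\theta}.
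\end{align*}
The constants depend on $q$ only through its bounds.
\end{theorem}

The random field is recovered by the next lemma, which is proved in Section \ref{last}.

\begin{lemma}\label{recover}
Let $X_0(x)=\int e^{ix\cdot\xi}a(x,\xi)\,dW(\xi)$ with $a\in C_b(\R^d_x;L^2_\xi)$. Suppose that its covariance generates a global regular solution $u$ of \eqref{IVP}, and that $\|u(t)-H_\infty\|_{L^\infty}$ is integrable in $t$ and tends to zero, for some continuous $H_\infty\in L^1$. Then $u$ is the covariance of a centered circular Gaussian solution of \eqref{NLH} with data $X_0$. Furthermore, $H_\infty=H_{f_\infty}$ for some $f_\infty\in L^2$, and $e^{-it\Delta}\gamma(t)e^{it\Delta}$ converges in operator norm.
\end{lemma}

The perturbation does not become small in any operator norm. What decays is the size of its Fourier coefficients in windows of side $R\simeq t$. If the data are independent on distant sets, these coefficients are typically of order $R^{-d/2}$. We alternate between three steps along a sequence of scales $R_{n+1}=R_n^{1+\beta}$.

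\emph{Evolution.} If all Fourier coefficients at scale $R$ are at most $R^{-\alpha}$, with $\alpha>1$, then the nonlinearity is perturbative up to time $R$. This step is deterministic. It also shows that the solution essentially depends only on the disorder within distance slightly more than $R$.

\emph{Averaging.} By this locality, a coefficient at scale $R_{n+1}$ is an average of nearly independent coefficients at scale $R_n$. We subtract the expectation, which renormalizes the steady state. With overwhelming probability the remainder is smaller by almost $(R_n/R_{n+1})^{d/2}$. Hence any exponent $\alpha<d/2$ propagates, and $\alpha>1$ is possible when $d\ge3$.

\emph{Resampling.} In infinite volume the averaging step fails somewhere, and we repair these places. The repair must have finite range, so that the next averaging step is possible. It must also commute with \emph{all} translations. Otherwise the expectation would acquire periodic components, which no averaging removes.

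The norms we use are of the modulation type familiar from Sj\"ostrand's algebra \cite{Sj}. Induction on scales with very improbable bad events follows the tradition of \cite{FS,BK}. The resampling is a stationary continuum form of the Lov\'asz local lemma \cite{EL}. It borrows the control of conditional probabilities from \cite{Be,FG} and the selection of centres from \cite{Lu}.

\subsection{Organization}
Section 2 contains bounds for the resolvent of the linearized equation. Section 3 introduces the norms. Section 4 proves the resampling lemma, and Section 5 carries out the evolution step. Section 6 contains the induction and the proofs of the main results. Section 7 proves Lemma \ref{recover} and Proposition \ref{necessary}.

Below, $A$ denotes an exponent that may be taken as large as we wish, and $D=-i\nabla$.

\section{Linear response}
Let $\Gamma(\cdot,k)$ be the resolvent of $K(\cdot,k)$, that is, $\Gamma=K-K*\Gamma$ with convolution on $[0,\infty)$. Without derivatives, the following bound is standard; compare \cite{BMM,Y}.

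\begin{lemma}\label{resolvent}
Assume \eqref{P}. For $R\ge1$, $0\le\tau\le R$ and all $j,A$,
\begin{align}\label{res}
 |\nabla_k^j\Gamma(\tau,k)|\lesssim_{j,A}R^j(|k|+R^{-1})\Br{\tau k}^{-A}.
\end{align}
\end{lemma}

\begin{proof}
For $k=0$ we have $\Gamma=0$. For $k\ne0$, the rescaled kernel $K^\flat(s)=|k|^{-1}K(s/|k|,k)$ satisfies $|K^\flat(s)|\lesssim\Br{s}^{-A}$ uniformly in $k$, because $|\sin(s|k|)|\le s|k|$. Let $\CK$ be its Laplace transform. On the imaginary axis, $\CK$ and each of its derivatives are bounded in $L^2\cap L^\infty$. By \eqref{P}, the function
\begin{align*}
 \frac{\CK}{1+\CK}=\CK-\frac{\CK^2}{1+\CK}
\end{align*}
belongs to the Hardy space of the right half-plane, so it is the Laplace transform of the resolvent of $K^\flat$. All derivatives of the last term are bounded in $L^1$ on the imaginary axis. Hence this resolvent is $O(\Br{s}^{-A})$. Scaling back gives \eqref{res} for $j=0$.

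The kernel $K$ itself satisfies \eqref{res}. Indeed, $|\sin(\tau|k|^2)|\le|k|\Br{\tau k}$, and the derivatives of this sine of order $j\ge1$ are $O(R^{j-1}\Br{\tau k}^j)$. For $A\ge2$, kernels of size $(|k|+R^{-1})\Br{\tau k}^{-A}$ on $[0,R]$ are closed under convolution, because
\begin{align}\label{int}
 \int_0^R(|k|+R^{-1})\Br{y-\tau k}^{-2}d\tau\lesssim1\qquad(y,k\in\R^d).
\end{align}
Now \eqref{res} follows by induction on $j$ from $\nabla_k\Gamma=(\delta-\Gamma)*\nabla_kK*(\delta-\Gamma)$.
\end{proof}

\section{Preliminaries}\label{prelim}
In this section and in Section \ref{nonlinear}, we fix $R,\La\ge1$ and an integer $N\ge d+2$, and we let $\nu\in\{0,N\}$ and $0\le t\le R$. The parameter $R$ is the size of the spatial windows, and $\La$ is the scale beyond which we record decay. Implicit constants may depend on $d,N,w,H$, but not on $R,\La,t$. All functions are bounded and continuous.

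Fix an even real $\psi\in C_c^\infty((-1,1)^d)$ with $\sum_{j\in\Z^d}\psi(\cdot-j)=1$, and $\chi\in C_c^\infty$ equal to $1$ on $[-1,1]^d$. Define
\begin{align*}
 P_k=\psi(R(D_x-k)),\qquad Q_p=\psi(D_y-p),\qquad \Pi_{k,p}=P_kQ_p,
\end{align*}
and define $\wt P_k,\wt Q_p,\wt\Pi_{k,p}$ in the same way with $\chi$. Unless stated otherwise, $k\in R^{-1}\Z^d$ and $p\in\Z^d$.

A Fourier multiplier is \emph{adapted} to a point $(k,p)\in\R^{2d}$ if it equals $b(R(D_x-k),D_y-p)$, with $b$ in a fixed bounded subset of $C_c^\infty$. Its kernel is then $O(R^{-d}(1+|x|/R+|y|)^{-A})$. A positive function $E$ on $\R^{4d}$ is \emph{moderate} if, for a fixed $J$,
\begin{align*}
 E(k+k',p+p',x+x',y+y')\lesssim\big(1+R|k'|+|p'|+|x'|/R+|y'|\big)^JE(k,p,x,y).
\end{align*}
We write $v\prec E$ if $|\Pi_{k,p}v(x,y)|\lesssim E(k,p,x,y)$ for all $k,p,x,y$. The same terminology applies to functions of $x$ alone or of $y$ alone. Let $S(\tau)=e^{2i\tau\nabla_x\cdot\nabla_y}$.

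\begin{lemma}\label{window}
Let $E$ be moderate and $v\prec E$. If $T$ is adapted to $(k,p)\in\R^{2d}$, then $|Tv(x,y)|\lesssim E(k,p,x,y)$. For $|\tau|\le R$ we have $S(\tau)v\prec E(k,p,x-2\tau p,y-2\tau k)$.
\end{lemma}

\begin{proof}
We have $T=T\sum\Pi_{k',p'}$, where the sum runs over boundedly many lattice points with $R|k'-k|+|p'-p|\lesssim1$. The kernel bound gives the first claim. Next,
\begin{align*}
 \Pi_{k,p}S(\tau)v(x,y)=e^{2i\tau k\cdot p}(Tv)(x-2\tau p,y-2\tau k),\qquad T=e^{-2i\tau(D_x-k)\cdot(D_y-p)}\Pi_{k,p},
\end{align*}
and this $T$ is adapted when $|\tau|\le R$.
\end{proof}

Put $\BL{a}=1+|a|/\La$, and define
\begin{align*}
 M_t(k,p,y)&=\BL{p+k/2}\BL{p-k/2}\BL{y-2tk}, & E^\nu_t&=M_t^{-2N}(R\La M_t+|x|)^\nu,\\
 m_t(k)&=\BL{k}\BL{2tk}, & e^\nu_t&=m_t^{-2N}(R\La m_t+|x|)^\nu .
\end{align*}
These functions are moderate. Our norms are
\begin{align*}
 \|v\|_{t,\nu}=\sup_{k,p,x,y}\frac{|\Pi_{k,p}v(x,y)|}{E^\nu_t(k,p,x,y)},\qquad
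 \tn{\rho}_{t,\nu}=\sup_{k,x}\frac{|P_k\rho(x)|}{e^\nu_t(k,x)}.
\end{align*}
The norms with $\nu=0$ are translation invariant in $x$. Those with $\nu=N$ are weaker, and they will measure the influence of distant disorder near the origin. We shall often use that $M\mapsto M^{-2N}(R\La M+|x|)^\nu$ is decreasing, that
\begin{align}\label{size}
 |k|+|p|\lesssim\La M_t(k,p,y),\qquad |y|\lesssim R\La M_t(k,p,y),
\end{align}
and that, for $J\ge d+1$ and $0<h\le2\La$,
\begin{align}\label{sum}
 \sum_{l\in h\Z^d}\BL{a-l}^{-J}\lesssim(\La/h)^d,\qquad
 \sum_{l\in h\Z^d}\BL{a-l}^{-J}\BL{a'-l}^{-J}\lesssim(\La/h)^d\BL{a-a'}^{-J}.
\end{align}

\begin{lemma}\label{basic}
For $0\le s\le t\le R$,
\begin{gather}
 \|S(t-s)v\|_{t,\nu}\lesssim\|v\|_{s,\nu},\label{free}\\
 \tn{w*\rho}_{t,\nu}\lesssim\tn{\rho}_{t,\nu},\qquad \tn{\rho_v}_{t,\nu}\lesssim\La^d\|v\|_{t,\nu},\label{dens}\\
 \|v\|_{L^\infty}\lesssim\La^{2d}(R/\Br t)^d\|v\|_{t,0}.\label{sup}
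\end{gather}
\end{lemma}

\begin{proof}
With $\tau=t-s$ we have $M_s(k,p,y-2\tau k)=M_t(k,p,y)$. By \eqref{size},
\begin{align}\label{transport}
 E_s^\nu(k,p,x-2\tau p,y-2\tau k)\lesssim E_t^\nu(k,p,x,y),
\end{align}
so \eqref{free} follows from Lemma \ref{window}. The first bound in \eqref{dens} follows from the moments of $w$. By \eqref{sum},
\begin{align*}
 \sum_pM_t(k,p,y)^{-J}\lesssim\La^d\BL{k}^{-J}\BL{y-2tk}^{-J}.
\end{align*}
Taking $y=0$ and $J=2N,\,2N-\nu$ gives the second bound in \eqref{dens}. For \eqref{sup}, take $J=2N$ and sum over $k$, using the last factor if $t\ge1$ and the first one if $t\le1$.
\end{proof}

\begin{lemma}\label{scale}
Let $R'\ge R$ and $\La'\ge\La$, and mark the corresponding objects with a prime. Then
\begin{align*}
 |\Pi'_{k,p}v(x,y)|\lesssim M_t(k,p,y)^{-2N}\|v\|_{t,0},\qquad \|v\|'_{t,\nu}\lesssim\|v\|_{t,\nu}.
\end{align*}
\end{lemma}

\begin{proof}
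We have $\Pi'_{k,p}=P'_k\wt P_kQ_p$. Lemma \ref{window} bounds $\wt P_kQ_pv$ by $E_t^\nu\|v\|_{t,\nu}$, and $P_k'$ is a convolution in $x$ at scale $R'$. It remains to note that $E^0_t$ does not depend on $x$, and that $E_t^\nu\le(E_t^\nu)'$.
\end{proof}

We say that a continuous solution of \eqref{IVP} is \emph{regular} if for every $T$ there are $R\ge T$ and $\La$ such that $\sup_{t\le T}\|u(t)\|_{t,0}<\infty$, with $N=d+2$. By Lemma \ref{scale}, $R$ and $\La$ may be increased at will. Summing over $k,p$ as above shows that, locally uniformly in $t$, a regular solution is $O(\Br{y}^{-d-1})$ and has bounded $(x,y)$-derivatives up to order three.

The last lemma of this section provides a retraction into a ball.

\begin{lemma}\label{clip}
For $b>0$ there is a map $\Cl_b$, commuting with translations in $x$, such that $\Cl_bv=v$ whenever $\|v\|_{t,0}\le b$, and
\begin{align*}
 \|\Cl_bv\|_{t,0}\lesssim b,\qquad\|\Cl_bv_1-\Cl_bv_2\|_{t,\nu}\lesssim\|v_1-v_2\|_{t,\nu}.
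\end{align*}
\end{lemma}

\begin{proof}
Let $c_{k,p}(x,y)$ be the point nearest to $\Pi_{k,p}v(x,y)$ in the complex disc of radius $bM_t(k,p,y)^{-2N}$ about $0$. Put $\Cl_bv=\sum_{k,p}\wt\Pi_{k,p}c_{k,p}$. The claims follow because $\wt\Pi_{k,p}\Pi_{k,p}=\Pi_{k,p}$, projection onto a disc is $1$-Lipschitz, and the supports of the symbols have bounded overlap.
\end{proof}

\section{Stationary resampling}
By a \emph{noise} $\zeta$ we mean a countable family of independent stationary marked Poisson processes on $\R^d$. Its restrictions to disjoint sets are independent. An \emph{extension} of $\zeta$ is a noise $\zeta^+$ obtained by adding further independent processes.

An event $\CA$ has \emph{range} $\ell$ if it depends only on $\zeta|_{B_\ell}$. A measurable map $\Psi$ between configuration spaces has \emph{range} $r$ if it is everywhere defined, commutes with translations, and its output on any Borel set $U$ depends only on its input on $U+B_r$. We put
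\begin{align*}
 \Bad(\CA,\zeta)=\{x:\zeta-x\in\CA\},\qquad \bp_\ell(\CA)=\bP\big(|\Bad(\CA,\zeta)\cap B_\ell|>0\big),
\end{align*}
where $|\cdot|$ is Lebesgue measure. The next lemma makes a rare local event as rare as we please. The amount of modification does not depend on how rare we make it.

\begin{lemma}\label{resample}
There are $c,C>0$, depending only on $d$, with the following property. Let $\CA$ have range $\ell$, let $\bp_\ell(\CA)\le\delta$ with $0<\delta\le c$, and let $L\ge1$ be an integer. Then there are an extension $\zeta^+$ and a map $\Psi$ of range $CL\ell$, with values in the configuration space of $\zeta$, such that
\begin{align*}
 \bP(\Psi\zeta^+\ne\zeta\text{ in }B_\ell)\le C\delta^c,\qquad \bp_\ell(\Psi^{-1}\CA)\le e^{-cL}.
\end{align*}
\end{lemma}

\begin{proof}
We add independent copies $\zeta^1,\zeta^2,\dots$ of $\zeta^0=\zeta$, and Poisson processes $\CP_1,\dots,\CP_L$ of intensity $\ell^{-d}$.

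{\it Centres.} For $i=1,\dots,L$, let $\CC_i$ consist of the points of $\CP_i$ which have no other point of $\CP_i$ within distance $20\ell$, and no point of $\CC_1\cup\dots\cup\CC_{i-1}$ within distance $\ell$. The union $\CC$ is $\ell$-separated. If some $\CP_i$ has exactly one point in $B_{21\ell}$, and this point lies in $B_\ell$, then $\CC$ meets $B_{2\ell}$. These $L$ events are independent, and their probability depends only on $d$. Hence
\begin{align}\label{net}
 \bP(\CC\cap B_{2\ell}=\emptyset)\le e^{-cL}.
\end{align}
From now on we condition on $\CP_1,\dots,\CP_L$.

Call two centres \emph{neighbours} if their distance is at most $8\ell$. A centre has at most $d_0=d_0(d)$ neighbours, counting itself, and at most one in each $\CC_i$. For $a\in\CC_i$, let the \emph{cell} $U_a$ be $B_{4\ell}(a)$ with the balls $B_{4\ell}(a')$, $a'\in\CC_1\cup\dots\cup\CC_{i-1}$, removed. The cells are disjoint. Each ball $B_{4\ell}(a)$ is covered by the cells of the neighbours of $a$, and meets no other cell. The event
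\begin{align*}
 \CA_a=\{|\Bad(\CA,\cdot)\cap B_{3\ell}(a)|>0\}
\end{align*}
depends only on the configuration in $B_{4\ell}(a)$. By stationarity its probability is at most $C_0\delta$, with $C_0=C_0(d)$.

{\it Filling the cells.} Put $\lambda=(2C_0\delta)^{-1/d_0}$, so that $d_0/\lambda<1$ for small $\delta$. In round $i$ we fix the output on the cells of $\CC_i$. Let $\pi_i(a')$ be the probability of $\CA_{a'}$ when the values fixed in rounds $1,\dots,i$ are kept and the rest is sampled afresh. Thus $\pi_0(a')\le C_0\delta$.

If $a'$ has no neighbour in $\CC_i$, then $\pi_i(a')=\pi_{i-1}(a')$. Otherwise it has exactly one such neighbour $a$. Given the earlier rounds, $\pi_i(a')$ is then a function of the value chosen on $U_a$, and its mean for a fresh sample is $\pi_{i-1}(a')$. Call a value on $U_a$ \emph{acceptable} if $\pi_i(a')\le\lambda\pi_{i-1}(a')$ for all neighbours $a'$ of $a$. By Markov's inequality, a fresh sample is unacceptable with probability at most $d_0/\lambda$. We choose the first acceptable value among
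\begin{align*}
 \zeta^0|_{U_a},\ \zeta^1|_{U_a},\ \zeta^2|_{U_a},\ \dots
\end{align*}
Since the cells are disjoint, these are independent of the earlier rounds. So an acceptable one exists almost surely; if none does, we take $\zeta^0|_{U_a}$. Outside the cells we keep $\zeta$. This defines $\Psi$.

Each round, in the selection of centres and in the filling, adds $O(\ell)$ to the range. Boundedly many cells meet $B_\ell$, and each is modified with probability at most $d_0/\lambda$. This gives the first inequality. Almost surely, $\pi_L(a)\le\lambda^{d_0}C_0\delta=1/2$ for all $a\in\CC$. But $\pi_L(a)$ is the indicator of $\Psi\zeta^+\in\CA_a$, so it vanishes. If $a\in B_{2\ell}$, then $B_\ell\subset B_{3\ell}(a)$. The second inequality therefore follows from \eqref{net}.
\end{proof}

\section{Nonlinear analysis}\label{nonlinear}
\subsection{The quadratic term}
\begin{lemma}\label{product}
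We have
\begin{align*}
 \|\CN(w*\rho_{v_1},v_2)\|_{t,\nu}\lesssim\La^{2d}(R/\Br t)^d\min\big(\|v_1\|_{t,\nu}\|v_2\|_{t,0},\ \|v_1\|_{t,0}\|v_2\|_{t,\nu}\big).
\end{align*}
\end{lemma}

\begin{proof}
Let $V=w*\rho_{v_1}$. We treat $V(x+y/2)v_2$; the other term is symmetric. The function $(P_lV)(x+y/2)$ has its spectrum in $\{(l',l'/2):|l'-l|\lesssim1/R\}$. Hence
\begin{align}\label{para}
 \Pi_{k,p}\big(V(x+y/2)v_2\big)=\Pi_{k,p}\sum_{l\in R^{-1}\Z^d}(P_lV)(x+y/2)\,T_lv_2,
\end{align}
with $T_l$ adapted to $(k-l,p-l/2)$. Write $M=M_t(k,p,y)$ and
\begin{align*}
 M^l=M_t(k-l,p-l/2,y)=\BL{p+k/2-l}\BL{p-k/2}\BL{y-2tk+2tl}.
\end{align*}
For $J\ge d+1$ we have
\begin{align}\label{algebra}
 \sum_lm_t(l)^{-J}(M^l)^{-J}\lesssim(\La R/\Br t)^dM^{-J}.
\end{align}
Indeed, if $t\ge1$ we use $\BL{p+k/2}\le\BL{l}\BL{p+k/2-l}$, and apply \eqref{sum} to the factors containing $2tl$, with $h=2t/R$. If $t\le1$ we exchange the roles of the two pairs of factors and take $h=1/R$.

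Suppose that $\|v_1\|_{t,\nu}=\|v_2\|_{t,0}=1$. By \eqref{dens}, \eqref{size} and Lemma \ref{window}, the $l$-th term of the sum in \eqref{para} is at most a constant times
\begin{align*}
 \La^d\Big(m_t(l)^{-2N}(R\La M+|x|)^\nu+(R\La)^\nu m_t(l)^{\nu-2N}\Big)(M^l)^{-2N}.
\end{align*}
If instead $\|v_1\|_{t,0}=\|v_2\|_{t,\nu}=1$, it is at most a constant times
\begin{align*}
 \La^dm_t(l)^{-2N}\Big((M^l)^{-2N}|x|^\nu+(R\La)^\nu(M^l)^{\nu-2N}\Big).
\end{align*}
In both cases \eqref{algebra}, with $J=2N$ and $J=2N-\nu$, bounds the sum by $C\La^{2d}(R/\Br t)^dE_t^\nu$. This bound is moderate, so it survives the application of $\Pi_{k,p}$.
\end{proof}

Duhamel's formula, \eqref{free}, Lemma \ref{product} and Gronwall's inequality show that regular solutions are unique.

\subsection{The response of a renormalized steady state}
The steady state will change at each scale. The total change is small, but not compared with negative powers of $\La$. So its effect must be estimated with no loss of $\La$. For a function $G(y)$ put
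\begin{align*}
 [G]_\La=\sup_{p,y}\Br{p}^{d+1}\Br{y}^3\big(\BL{p}\BL{y}\big)^{4N}|Q_pG(y)|.
\end{align*}
This is nonincreasing in $\La$, and $[H]_\La\lesssim1$. Fix $t_0\in[0,R]$, and define
\begin{align*}
 \CD_G\rho(t)=\int_{t_0}^tS(t-s)\,\CN(w*\rho(s),G)\,ds,\qquad \CL_G\rho(t,x)=\CD_G\rho(t,x,0).
\end{align*}

\begin{lemma}\label{background}
For $t_0\le t\le R$,
\begin{align*}
 \|\CD_G\rho(t)\|_{t,\nu}+\tn{\CL_G\rho(t)}_{t,\nu}\lesssim[G]_\La\sup_{t_0\le s\le t}\tn{\rho(s)}_{s,\nu}.
\end{align*}
\end{lemma}

\begin{proof}
Normalize both factors on the right to $1$, and let $V=w*\rho(s)$. Inside $\Pi_{k,p}(V(x\pm y/2)G)$ we may replace $V$ by $V_k$ and $G$ by $G_\pm$, their images under cutoffs adapted to $k$ and to $p\mp k/2$. Put $\Theta_\pm=\BL{p\mp k/2}\BL{y}$. Then $M_s(k,p,y)\le m_s(k)\Theta_\pm^2$. Together with \eqref{size}, this gives
\begin{align*}
 e_s^\nu(k,x+\vartheta y)\,\Theta_\pm^{-4N}\lesssim E_s^\nu(k,p,x,y)\qquad(|\vartheta|\le1/2).
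\end{align*}
We claim that
\begin{align}\label{NG}
 \CN(V,G)\prec(|k|+R^{-1})\Br{y}^{-2}\sum_\pm\Br{p\pm k/2}^{-d-1}E^\nu_s(k,p,x,y).
\end{align}
For $|k|\ge1$ this follows by estimating the two terms of $\CN$ separately. For $|k|\le1$ we can choose the same cutoff for $G_+$ and $G_-$, and write
\begin{align*}
 V_k(x+y/2)-V_k(x-y/2)=\int_{-1/2}^{1/2}y\cdot\nabla V_k(x+\vartheta y)\,d\vartheta .
\end{align*}
Since $|\nabla V_k|\lesssim(|k|+R^{-1})e^\nu_s$, we obtain \eqref{NG} again.

The right side of \eqref{NG} is moderate. By Lemma \ref{window}, \eqref{transport} and \eqref{int},
\begin{align*}
 \CD_G\rho(t)\prec\sum_\pm\Br{p\pm k/2}^{-d-1}E_t^\nu(k,p,x,y).
\end{align*}
This bounds $\CD_G\rho$. Finally, $M_t(k,p,0)\ge m_t(k)$ gives $E^\nu_t(k,p,x,0)\le e^\nu_t(k,x)$, and summing over $p$ bounds $\CL_G\rho$.
\end{proof}

\subsection{Evolution up to time $R$}
If $u=G(y)+v$, the equation in \eqref{IVP} becomes
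\begin{align}\label{veq}
 \partial_tv=2i\nabla_x\cdot\nabla_yv+\CN(w*\rho_v,G)+\CN(w*\rho_v,v).
\end{align}

\begin{proposition}\label{step}
Assume \eqref{P}. There is $c_0>0$, independent of $R$, $\La$ and $t_0$, such that the following holds. Suppose that
\begin{align*}
 [G-H]_\La\le c_0,\qquad \La^{4d}R\,(R/\Br{t_0})^d\,a\le c_0 .
\end{align*}
If $\|v(t_0)\|_{t_0,0}\le a$, then \eqref{veq} has a solution on $[t_0,R]$ with
\begin{align*}
 \|v(t)\|_{t,0}\lesssim\La^d\|v(t_0)\|_{t_0,0}.
\end{align*}
Any two such solutions satisfy
\begin{align*}
 \|v_1(t)-v_2(t)\|_{t,\nu}\lesssim\La^d\|v_1(t_0)-v_2(t_0)\|_{t_0,\nu}.
\end{align*}
\end{proposition}

\begin{proof}
First replace the last term of \eqref{veq} by a given source $F$. The equation then reads $v=v^0+\CD_G\rho_v$, where
\begin{align*}
 v^0(t)=S(t-t_0)v(t_0)+\int_{t_0}^tS(t-s)F(s)\,ds .
\end{align*}
Its density solves
\begin{align}\label{volterra}
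 (1-\CL_H)\rho_v=\rho_{v^0}+\CL_{G-H}\rho_v .
\end{align}
We have $\CN(e^{ik\cdot x},H)=2\sin(k\cdot y/2)H(y)e^{ik\cdot x}$, and on such a function $S(\tau)$ replaces $y$ by $y-2\tau k$. Therefore
\begin{align*}
 \CL_H\rho(t)=-\int_{t_0}^tK(t-s,D)\rho(s)\,ds,\qquad
 (1-\CL_H)^{-1}\rho(t)=\rho(t)-\int_{t_0}^t\Gamma(t-s,D)\rho(s)\,ds .
\end{align*}
By Lemma \ref{resolvent}, $\Gamma(\tau,D)\wt P_k$ is $(|k|+R^{-1})\Br{\tau k}^{-2N-2}$ times an adapted multiplier. Also $e_s^\nu\lesssim\Br{(t-s)k}^{2N}e_t^\nu$ for $s\le t$. By \eqref{int}, $(1-\CL_H)^{-1}$ is thus bounded in the norm $\sup_t\tn{\cdot}_{t,\nu}$.

If $c_0$ is small, Lemma \ref{background} lets us solve \eqref{volterra} by a Neumann series. Using \eqref{free}, \eqref{dens} and Lemma \ref{background} once more, we obtain
\begin{align}\label{linear}
 \sup_t\|v(t)\|_{t,\nu}\lesssim\La^d\Big(\|v(t_0)\|_{t_0,\nu}+\int_{t_0}^R\|F(s)\|_{s,\nu}\,ds\Big).
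\end{align}

Now take $F=\CN(w*\rho_v,v)$. We work with continuous functions on $[t_0,R]\times\R^{2d}$ such that $\sup_t\|v(t)\|_{t,0}\le C\La^d\|v(t_0)\|_{t_0,0}$, for a large constant $C$. By \eqref{linear} and Lemma \ref{product}, the contribution of $F$ is Lipschitz in $v$, for both values of $\nu$, with constant at most a multiple of
\begin{align*}
 \La^d\cdot R\cdot\La^{2d}(R/\Br{t_0})^d\cdot\La^da\le c_0 .
\end{align*}
The contraction principle with $\nu=0$ gives the solution. The same Lipschitz bound gives the estimate for differences.
\end{proof}

\section{Proof of the main results}
We prove Theorem \ref{cov} in Sections \ref{s61}--\ref{s64}. All constants are independent of the level $n$ and of $\ep$, and $\ep$ is taken small enough.

\subsection{The scales and a truncated evolution}\label{s61}
Put
\begin{align*}
 \alpha=\frac{d-\theta}{2},\qquad\beta=\frac{\theta}{4d},\qquad\kappa=\frac{\beta\theta}{20d},\qquad N=\Big\lceil\frac{d+2}{\kappa}\Big\rceil,
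\end{align*}
and
\begin{gather*}
 R_{-1}=0,\qquad R_0=\ep^{-\theta/(2d)},\qquad R_{n+1}=R_n^{1+\beta},\qquad\La_n=R_n^\kappa\quad(n\ge0),\\
 a_n=\ep R_0^dR_n^{-\alpha},\qquad b_n=a_n(R_n/R_{n+1})^{d/2}\La_n^{2d}.
\end{gather*}
We write $\|\cdot\|^{(n)}_{t,\nu}$ for the norm with parameters $(R_n,\La_n)$. When $n$ is fixed, we abbreviate $R,\La,R',\La'$ for $R_n,\La_n,R_{n+1},\La_{n+1}$, and primes refer to level $n+1$. The following inequalities are read off from the exponents:
\begin{gather}
 \La_n^{4d}R_n\big(R_n/\Br{R_{n-1}}\big)^da_n\le\ep^{1-\theta},\label{small}\\
 \La b_n\le(\La')^{-d-1}a_{n+1},\label{gain}\\
 \ep R\La^{-N}\le b_n/R,\qquad a_n(\La/\La')^{2N}\le b_n .\label{errors}
\end{gather}
For \eqref{small} we use $1+\beta d+4d\kappa<\alpha$, which holds because $d\ge3$. For \eqref{gain} we use $a_{n+1}/b_n=R^{\beta\theta/2}\La^{-2d}\ge\La^{2d}$. For \eqref{errors} we use $b_n\ge a_nR^{-\beta d/2}\ge\ep R^{-d}$ and $\kappa N\ge d+2$.

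We shall choose deterministic functions $g_n(y)$ with
\begin{align}\label{gn}
 [g_n]_{\La_{n+1}}\lesssim a_n\La_{n+1}^{d+4},
\end{align}
and put $G_n=H+g_0+\dots+g_{n-1}$. Then $[G_n-H]_{\La_n}\lesssim\ep^{1-\theta}$.

For \emph{every} configuration $\si$, let $v_n(\si;t)$ be the solution of \eqref{veq} on $[R_{n-1},R_n]$, with $G=G_n$, whose initial value is given by
\begin{align}\label{restart}
 v_0(\si;0)=\ep q(\si),\qquad v_{n+1}(\si;R_n)=\Cl\big(v_n(\si;R_n)-g_n\big).
\end{align}
Here $\Cl$ is the map of Lemma \ref{clip} at level $n+1$, with $t=R_n$ and $b=\La_{n+1}^{-d-1}a_{n+1}$. Note that $v_n$ involves only $g_0,\dots,g_{n-1}$. If $\Cl$ never changes its argument, then $u=G_n+v_n$ is a global regular solution of \eqref{IVP}.

\begin{lemma}\label{truncated}
The functions $v_n$ are well defined, measurable in $\si$, and satisfy $v_n(\si;t,x,y)=v_n(\si-x;t,0,y)$. Moreover,
\begin{align}\label{bound}
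 \|v_n(\si;t)\|^{(n)}_{t,0}\le a_n,
\end{align}
and, if $\si_1=\si_2$ in $B_r$,
\begin{align}\label{local}
 \|v_n(\si_1;t)-v_n(\si_2;t)\|^{(n)}_{t,N}\le\ep R_nr^{-N}.
\end{align}
\end{lemma}

\begin{proof}
The multiplier $\Pi_{k,p}(1-\Delta_{x,y})^{-2N}$ is $(1+|k|+|p|)^{-4N}$ times an adapted one. Hence $\|\ep q\|^{(0)}_{0,0}\lesssim\ep\le\La_0^{-d-1}a_0$. By Lemma \ref{clip}, the initial value of each $v_n$ therefore has norm $O(\La_n^{-d-1}a_n)$. In view of \eqref{small}, Proposition \ref{step} applies and yields \eqref{bound}. The iteration in its proof preserves measurability and commutes with translations.

The difference $q(\si_1)-q(\si_2)$ vanishes where $1+|x|+|y|<r$. So each of its derivatives is $O(\Br{y}^{-A}\Br{x}^Nr^{-N})$, and $\|\ep q(\si_1)-\ep q(\si_2)\|^{(0)}_{0,N}\lesssim\ep r^{-N}$. The function $g_n$ is the same for both configurations. By Lemmas \ref{scale} and \ref{clip} and Proposition \ref{step}, level $j$ multiplies the norm of the difference by at most $C\La_j^d$. Finally,
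\begin{align*}
 \prod_{j\le n}C\La_j^d\le\prod_{j\le n}\La_j^{d+1}\le R_n^{\kappa(d+1)(1+\beta)/\beta}\le R_n^{1/2}.
\end{align*}
This proves \eqref{local}.
\end{proof}

\subsection{Averaging}\label{s62}
Fix $n$. Suppose that $g_0,\dots,g_{n-1}$ have been chosen. Suppose also that we have a noise $\zeta_n$ and a random configuration $\si_n=\Phi_n\zeta_n$, where $\Phi_n$ has range $O(R\La^3)$. At level $0$ we take $\zeta_0=\si_0=\si$. In this subsection everything is evaluated at time $t=R$.

Since $\si_n$ is stationary, the function
\begin{align*}
 \bar v_n(y)=\bE\,v_n(\si_n;R,x,y)
\end{align*}
does not depend on $x$. By \eqref{bound} with $k=0$, we have $|Q_p\bar v_n(y)|\le a_n\BL{p}^{-4N}\BL{y}^{-2N}$. Define
\begin{align*}
 g_n=\sum_{|p|\le\La'}\wt Q_p\big(1_{\{|y|\le\La'\}}Q_p\bar v_n\big).
\end{align*}
Then $Q_pg_n$ vanishes unless $|p|\lesssim\La'$, and it is $O(a_n\Br{(|y|-\La')_+}^{-A})$. This gives \eqref{gn}, and also
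\begin{align}\label{gnorm}
 \|g_n\|_{L^\infty}\lesssim a_n(\La')^d,\qquad\|g_n\|_{L^1}\lesssim a_n(\La')^{2d}.
\end{align}
For $|a|\ge\La'$ we have
\begin{align}\label{tail}
 \BL{a}\ge\frac{\La'}{2\La}\Br{a}_{\La'} .
\end{align}
Now $\bar v_n-g_n$ is the sum of the pieces $\wt Q_pQ_p\bar v_n$, restricted as in the definition of $g_n$ to the region where $|p|>\La'$ or $|y|>\La'$. So \eqref{tail} and \eqref{errors} give
\begin{align}\label{meantail}
 \|\bar v_n-g_n\|^{(n+1)}_{R,0}\lesssim a_n(\La/\La')^{2N}\le b_n .
\end{align}

Let the \emph{core} be the compact set of $(k,p,y)\in(R')^{-1}\Z^d\times\Z^d\times\R^d$ with $|p\pm k/2|\le\La'$ and $|y-2Rk|\le\La'$. For any configuration $\si$ put
\begin{align*}
 \Dev_n(\si;x)=\max_{\text{core}}\big|\Pi'_{k,p}\big(v_n(\si;R)-\bar v_n\big)(x,y)\big| .
\end{align*}
This is continuous in $x$, and $\Dev_n(\si;x)=\Dev_n(\si-x;0)$.

\begin{lemma}\label{inactive}
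If $\Dev_n(\si;x)\le3b_n$ for all $x$, then $v_{n+1}(\si;R)=v_n(\si;R)-g_n$.
\end{lemma}

\begin{proof}
On the core we have $M'_R\le8$. Outside the core, Lemma \ref{scale}, \eqref{bound}, \eqref{tail} and \eqref{errors} give
\begin{align*}
 |\Pi'_{k,p}(v_n-\bar v_n)|\lesssim a_nM_R^{-2N}\lesssim b_n(M'_R)^{-2N}.
\end{align*}
With \eqref{meantail} we obtain $\|v_n-g_n\|^{(n+1)}_{R,0}\lesssim b_n$. By \eqref{gain}, this is below the level at which $\Cl$ acts.
\end{proof}

Put $\ell_n=2R'(\La')^2$.

\begin{lemma}\label{concentration}
We have $\bP\big(\sup_{|x|\le\ell_n}\Dev_n(\si_n;x)>b_n\big)\le e^{-\La_n}$.
\end{lemma}

\begin{proof}
Fix $x$ and a point $(k,p,y)$ of the core. Let $F(\si)=(\wt P_kQ_pv_n(\si;R))(0,y)$, where $\wt P_k$ is taken at level $n$. Let $\varphi$ be the kernel of $P'_k$, so that $|\varphi(x')|\lesssim(R')^{-d}\Br{x'/R'}^{-A}$. Then
\begin{align}\label{average}
 \Pi'_{k,p}\big(v_n(\si_n;R)-\bar v_n\big)(x,y)=\int\varphi(x-x')\big(F(\si_n-x')-\bE F(\si_n)\big)\,dx'.
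\end{align}
Let $r=R\La^2$, and put $Z(x')=F\big((\si_n-x')|_{B_r}\big)$. By Lemma \ref{window} and \eqref{bound}, $|Z|\lesssim a_n$. At the origin we have $E_R^N\le(R\La)^N$, so \eqref{local} and \eqref{errors} give
\begin{align}\label{localerror}
 |F(\si_n-x')-Z(x')|\lesssim\ep R(R\La/r)^N\le b_n/R .
\end{align}
Thus \eqref{average} equals $I+O(b_n/R)$, where $I=\int\varphi(x-x')(Z(x')-\bE Z(0))\,dx'$.

The variable $Z(x')$ depends only on $\zeta_n$ in $B_{s/2}(x')$, with $s=CR\La^3\le R'$. We write $I$ as the average over $x_0\in[0,s)^d$ of
\begin{align*}
 \sum_{j\in\Z^d}s^d\varphi(x-x_0-sj)\big(Z(x_0+sj)-\bE Z(0)\big).
\end{align*}
The terms are independent, centered and bounded. The squares of their bounds sum to at most
\begin{align*}
 Ca_n^2(s/R')^d\lesssim b_n^2\La^{-d}.
\end{align*}
Hoeffding's lemma bounds the exponential moments of each such sum, and Jensen's inequality transfers the bound to $I$. Hence
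\begin{align*}
 \bP(|I|>b_n/4)\le4\exp(-c\La^d).
\end{align*}

By Lemmas \ref{window} and \ref{scale}, the left side of \eqref{average} has $(x,y)$-gradient $O(\La'a_n)$ on the core. It is therefore enough to control it on a net of mesh $R^{-d}$ in $x$ and $y$, since $\La'a_nR^{-d}\le b_n/R$. The total number of values of $(k,p,x,y)$ is at most $R^C$. A union bound completes the proof, because $4R^C\exp(-c\La^d)\le e^{-\La}$.
\end{proof}

\subsection{Construction of $\si^\sharp$}\label{s63}
We now continue the induction from $(\zeta_n,\Phi_n)$ to $(\zeta_{n+1},\Phi_{n+1})$. Restricting a configuration to $B_{\ell_n/2}$ changes $\Dev_n(\cdot\,;0)$ by at most
\begin{align}\label{devlocal}
 C\ep R\,(2R'\La'/\ell_n)^N\le C\ep R\La^{-N}\le b_n,
\end{align}
by \eqref{local}, Lemma \ref{scale} and \eqref{errors}. On the configuration space of $\zeta_n$, define the event
\begin{align*}
 \CA_n=\big\{\zeta:\Dev_n\big((\Phi_n\zeta)|_{B_{\ell_n/2}};0\big)>2b_n\big\}\ \cup\ \Psi_{n-1}^{-1}\CA_{n-1}.
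\end{align*}
Here $\Psi_{n-1}$ is the resampling map of the previous level, and the second set is omitted if $n=0$. In this way, the rare failures of one resampling are handed over to the next.

Assume, as part of the induction, that $\Psi_{n-1}$ has range $O(R\La^3)$, that $\CA_{n-1}$ has range $\ell_{n-1}$, and that $\bp_{\ell_{n-1}}(\Psi_{n-1}^{-1}\CA_{n-1})\le e^{-c\La_n}$. Then $\CA_n$ has range $\ell_n$. By \eqref{devlocal}, Lemma \ref{concentration} and a covering of $B_{\ell_n}$,
\begin{align}\label{pn}
 \bp_{\ell_n}(\CA_n)\le e^{-\La_n}+C(\ell_n/\ell_{n-1})^de^{-c\La_n}\le\delta_n:=\exp(-\La_n^{1/2}),
\end{align}
where the second term is absent if $n=0$. We apply Lemma \ref{resample} with $L=\lceil\La_{n+1}\rceil$. It gives an extension $\zeta_{n+1}$ of $\zeta_n$ and a map $\Psi_n$ of range $O(R_{n+1}\La_{n+1}^3)$ such that
\begin{align}\label{modify}
 \bP(\Psi_n\zeta_{n+1}\ne\zeta_n\text{ in }B_{\ell_n})\le C\delta_n^c,\qquad\bp_{\ell_n}(\Psi_n^{-1}\CA_n)\le e^{-c\La_{n+1}}.
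\end{align}
Put $\Phi_{n+1}=\Phi_n\Psi_n=\Psi_0\cdots\Psi_n$. Its range is at most $C\sum_{j\le n+1}R_j\La_j^3=O(R_{n+1}\La_{n+1}^3)$. This closes the induction.

All the $\zeta_n$ are parts of a single noise. For $m\ge n$ let $\zeta_n^m=\Psi_n\cdots\Psi_{m-1}\zeta_m$, so that $\zeta_n^n=\zeta_n$ and $\zeta_0^m=\si_m$. The composition has range at most $\ell_m/2$. By \eqref{modify},
\begin{align}\label{stabilize}
 \bP(\zeta_n^{m+1}\ne\zeta_n^m\text{ in }B_{\ell_m/2})\le C\delta_m^c .
\end{align}
By the Borel--Cantelli lemma, almost surely $\zeta_n^m$ is eventually constant in $m$ on each bounded set. Call the limit $\zeta_n^\sharp$, and put $\si^\sharp=\zeta_0^\sharp$. Since $\Phi_n$ has finite range, $\si^\sharp=\Phi_n\zeta_n^\sharp$ for every $n$.

The pair $(\si,\si^\sharp)$ is a translation-equivariant function of a noise, so it is stationary and mixing. By \eqref{stabilize},
\begin{align*}
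 \bP(\si^\sharp\ne\si\text{ in }B_1)\le C\sum_m\delta_m^c\le\exp(-\La_0^{1/3}).
\end{align*}
As $\La_0$ is a fixed negative power of $\ep$, a union bound gives property (i), for a small $c>0$.

The definition of the events implies $\Bad(\CA_n,\zeta_n^m)\subset\Bad(\CA_m,\zeta_m)$. By \eqref{pn}, almost surely the latter set is null in $B_{\ell_m}$ for all large $m$. Hence $\Bad(\CA_n,\zeta_n^\sharp)$ is almost surely a null set, for every $n$. By \eqref{devlocal}, this means that
\begin{align*}
 \Dev_n(\si^\sharp;x)\le3b_n
\end{align*}
for almost every $x$, and then for every $x$ by continuity. Lemma \ref{inactive} shows that, for $\si^\sharp$, the map $\Cl$ in \eqref{restart} never changes its argument.

\subsection{Conclusion}\label{s64}
\begin{proof}[\bf Proof of Theorem \ref{cov}]
We have just seen that, almost surely, $u=G_n+v_n(\si^\sharp)$ on $[R_{n-1},R_n]$ defines a global regular solution. Uniqueness was noted after Lemma \ref{product}. By \eqref{gnorm}, the series $H_\infty=H+\sum_ng_n$ converges uniformly and in $L^1$. For $t\in[R_{n-1},R_n]$, the bounds \eqref{sup}, \eqref{bound} and \eqref{gnorm} give
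\begin{align*}
 \|u(t)-H_\infty\|_{L^\infty}\lesssim\La_n^{2d}\big(R_n/\Br{R_{n-1}}\big)^da_n\le\ep^{1-\theta}R_n^{-d/2+\theta}\lesssim\ep^{1-\theta}\Br{t}^{-d/2+\theta}.
\end{align*}

By stationarity, $\bE u(t,x,y)$ does not depend on $x$. Put $V=w*(\rho_u-H_\infty(0))$. Then $\bE V$ is constant in $x$, so $\bE\,\CN(V,H_\infty)=0$. Consequently
\begin{align*}
 |\partial_t\bE u|=|\bE\,\CN(V,u-H_\infty)|\lesssim\ep^{2-2\theta}\Br{t}^{-d+2\theta},
\end{align*}
and integration gives $\|H_\infty-H-\ep\bE q(\si^\sharp;0,\cdot)\|_{L^\infty}\lesssim\ep^{2-2\theta}$. Finally,
\begin{align*}
 |\bE q(\si^\sharp;0,y)-\bE q(\si;0,y)|\lesssim\Br{y}^{-d}\,\bP(\si^\sharp\ne\si\text{ in }B_{1+|y|})\lesssim\exp(-\ep^{-c}).
\end{align*}
This proves the last estimate of the theorem.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main} and Corollary \ref{weak}]
Theorem \ref{main} follows from Theorem \ref{cov} with $H=H_f$ and from Lemma \ref{recover}, since $d/2-\theta>1$. Convergence of covariances implies convergence of finite-dimensional distributions, because the fields are centered circular Gaussian.

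For the corollary, $u$ solves the equation with interaction $\ep w$ if and only if $\ep u$ solves it with interaction $w$. The covariance of $X_0$ is a local kernel, and $H=0$ satisfies \eqref{P}. We apply Theorem \ref{cov} to $\ep u$, and then Lemma \ref{recover} to $u$.
\end{proof}

\section{Proof of the remaining statements}\label{last}
\begin{proof}[\bf Proof of Lemma \ref{recover}]
The function $\overline{u(t,x,-y)}$ is a regular solution with the same data. By uniqueness it equals $u$, so $V=w*\rho_u$ is real. It is also bounded and continuous. Let $U(t)$ be the unitary propagator of $-\Delta+V(t)$.

Since $u=O(\Br{y}^{-d-1})$, Schur's test shows that $\gamma(t)$ is a bounded operator, locally uniformly in $t$. Both $\gamma(t)$ and $U(t)\gamma(0)U(t)^*$ solve $i\partial_t\gamma=[-\Delta+V,\gamma]$ with this given $V$. By Gronwall's inequality in operator norm, they are equal.

Let $T:L^2_\xi\to L^2_x$ have the kernel $e^{ix\cdot\xi}a(x,\xi)$. It is bounded, because $TT^*=\gamma(0)$. The operator $T(t)=U(t)T$ satisfies $T(t)T(t)^*=\gamma(t)$, and $\gamma(t)$ has a bounded continuous kernel. Therefore $T(t)^*h$ converges in $L^2_\xi$ when $h$ runs through an approximate identity at a point $x$. Call the limit $\overline{\phi(t,x,\cdot)}$. Then $\phi$ is the kernel of $T(t)$, and
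\begin{align*}
 X(t,x)=\int\phi(t,x,\xi)\,dW(\xi)
\end{align*}
is a centered circular Gaussian field with covariance $\gamma(t)$. It solves $i\partial_tX=(-\Delta+V)X$ in the sense of distributions, with $X(0)=X_0$. Since $\BE[|X|^2]=\rho_u$, this is \eqref{NLH}.

The kernel $H_\infty(x-x')$ is a limit of covariances, so $H_\infty$ is positive definite. It is also continuous and integrable. By Bochner's theorem, $H_\infty=H_{f_\infty}$ for some $f_\infty\in L^2$. With $\mu_\infty=\hat w(0)H_\infty(0)$, we have $V-\mu_\infty\in L^1_tL^\infty_x$. Hence $e^{it(\mu_\infty-\Delta)}U(t)$ converges in operator norm, and so does $e^{-it\Delta}\gamma(t)e^{it\Delta}$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{necessary}]
Suppose that $u$ is a global regular solution and that $\rho_u(t)\to\rho_\infty$ uniformly, for a constant $\rho_\infty$. The equation at $y=0$ reads
\begin{align*}
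 \partial_t\rho_u=2i\nabla_x\cdot(\nabla_yu)(t,x,0),
\end{align*}
and $\nabla_yu$ is bounded on finite time intervals. So the limit of the averages of $\rho_u(t)$ over $B_r$, as $r\to\infty$, does not depend on $t$. By the ergodic theorem, almost surely
\begin{align*}
 \rho_\infty=\bE\|f+\ep z(\si;0,\cdot)\|_{L^2}^2 .
\end{align*}

On the other hand, almost surely there are points $x_j$ such that $\si$ has no point in $B_j(x_j)$. The translates $u(t,x_j+x,y)$ are regular solutions with common bounds, and their data converge locally uniformly to $H_f(y)$. By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly to a regular solution with data $H_f$. By uniqueness, this limit is the constant solution $H_f$. Hence $|H_f(0)-\rho_\infty|\le\|\rho_u(t)-\rho_\infty\|_{L^\infty}$ for every $t$. It follows that $\rho_\infty=\|f\|_{L^2}^2$, which contradicts the assumption.
\end{proof}

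\end{document}
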